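\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\grad}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Large mass forces blow-up in the parabolic-parabolic Patlak-Keller-Segel model on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We study the Patlak-Keller-Segel system on $\Real^2$ in which the chemo-attractant solves $\eps c_t=\Delta c+u$, and ask whether the mass alone can force blow-up. We prove that no solution with mass above
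\[
M_\star(\eps)=8\pi+\frac{\pi(2\eps-1)_+^3}{3\eps^2}
\]
is global and bounded. The blow-up takes place in finite time if the mass is less than $16\pi$, with no symmetry assumption, and also if the data are radial, with no upper bound on the mass. In the remaining cases a global solution would have to exceed $\exp(t^\gamma)$ at most times. For $\eps\leq1/2$ the threshold is $8\pi$, as in the parabolic-elliptic model. The value $1/2$ is sharp: for every $\eps>1/2$ there are spreading solutions with mass above $8\pi$. The proof couples a new entropy dissipation formula in forward self-similar variables with an estimate on a truncated entropy.

\bigskip

\section{Introduction}
This paper concerns the parabolic-parabolic Patlak-Keller-Segel (PKS) system on $\Real^2$:
\begin{equation}\label{def:PP}
\left\{
\begin{array}{l}
u_t+\grad\cdot(u\grad c)=\Delta u,\\
\eps c_t=\Delta c+u,\qquad \eps>0,\\
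u(0)=u_0\geq0,\quad c(0)=c_0.
\end{array}
\right.
\end{equation}
Here $u$ is a density of cells, $c$ is the concentration of a chemical which they emit and follow, and $\eps$ is the relaxation time of that chemical \cite{Patlak,KS}. The mass $M=\norm{u(t)}_1$ is conserved. It is also unchanged by the scaling $(u,c)\mapsto(\lambda^2u,c)(\lambda^2t,\lambda x)$, so the problem is $L^1$ critical for every $\eps$.

In the parabolic-elliptic model, $\eps=0$, the mass decides between global existence and blow-up. Solutions are global if $M\leq8\pi$ and blow up in finite time if $M>8\pi$ \cite{BDP,Wei}; see \cite{BC} for a recent classification of the radial dynamics. The blow-up statement comes from the identity $\frac{d}{dt}\int\abs{x}^2u\,dx=4M-M^2/2\pi$, which does not survive when $\eps>0$.

For \eqref{def:PP}, solutions with $M<8\pi$ are still global \cite{CC,Miz13}. Above $8\pi$ both behaviors occur. Radial solutions which blow up in finite time were constructed in a disk in \cite{HV} and on the plane in \cite{Schweyer,Miz20}. These results require specially prepared data. On bounded domains, non-radial data of very negative free energy were shown in \cite{HW} to blow up in finite or infinite time. For higher dimensions see \cite{Winkler,LZ}. On the other hand, any mass can give rise to a global solution if $\eps$ is large enough \cite{BCD,CEM,BGK}. The forward self-similar solutions have mass below $8\pi$ when $\eps\leq1/2$ \cite{NSY}, while Biler, Corrias and Dolbeault \cite{BCD} found ones with mass above $8\pi$ for large $\eps$.

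These works leave open whether \eqref{def:PP} has a blow-up threshold at all. To our knowledge, there has been no pair $(\eps,M)$ with $\eps>0$ for which all solutions, or even all radial solutions, were known to blow up. The question is delicate because small changes to the model can remove the threshold. Bedrossian \cite{Bed} showed that, once a degradation term is added to the parabolic-elliptic model, sufficiently spread out data of any mass give global solutions.

We show that \eqref{def:PP} has a threshold for every $\eps$, and that it equals $8\pi$ precisely when $\eps\leq1/2$. As in \cite{Bed}, we pass to forward self-similar variables and study the entropy dissipation. We use these tools to rule out spreading. Our reference solution is the chemo-attractant emitted by a point source. Comparison with it produces an entropy which decreases at least at the rate $M-M_\star(\eps)$. The second estimate then shows that a very negative entropy forces an exponentially large dissipation.

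We work with the following data.
\begin{definition}[Admissible data]\label{def:adm}
The pair $(u_0,c_0)$ is \emph{admissible} if $u_0\geq0$, $u_0\in L^1\cap L^\infty$, $\int u_0\log(1+\abs{x}^2)dx<\infty$, and $c_0\in H^1\cap W^{1,\infty}$.
\end{definition}
Such data generate a unique solution on a maximal interval $[0,T_{\max})$, and $u$ is unbounded if $T_{\max}<\infty$ (Proposition \ref{prop:local}). Set
\begin{equation}\label{def:Mstar}
M_\star(\eps)=8\pi+\frac{\pi(2\eps-1)_+^3}{3\eps^2}.
\end{equation}

\begin{theorem}[Blow-up]\label{thm:blowup}
Let $\eps>0$ and let $(u_0,c_0)$ be admissible with $M>M_\star(\eps)$.
\begin{itemize}
\item[(i)] If $M<16\pi$, then $T_{\max}<\infty$.
\item[(ii)] If $u_0$ and $c_0$ are invariant under rotation by $2\pi/k$ for some integer $k>M/8\pi$, then $T_{\max}<\infty$. In particular this holds for all radial data.
\item[(iii)] In every case, either $T_{\max}<\infty$, or there are $\gamma>0$ and a set $Z\subset[1,\infty)$ with $\int_Z dt/t<\infty$ such that
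\begin{equation}\label{ineq:growth}
\norm{u(t)}_\infty\geq\exp(t^\gamma),\qquad t\in[1,\infty)\setminus Z.
\end{equation}
\end{itemize}
\end{theorem}

The second theorem shows that $8\pi$ is no longer the threshold once $\eps>1/2$.

\begin{theorem}[Spreading solutions]\label{thm:spread}
Let $\eps>1/2$. There is $M_1(\eps)>8\pi$ such that, for every $M\in(0,M_1(\eps)]$, the system \eqref{def:PP} has a global solution of mass $M$, with admissible data, of the form
\[
u(t,x)=\frac1{1+t}\,\theta\Big(\frac{x}{\sqrt{1+t}}\Big),\qquad c(t,x)=\psi\Big(\frac{x}{\sqrt{1+t}}\Big).
\]
\end{theorem}

\begin{remark}
Together, the theorems say that all solutions with $M>8\pi$ are unbounded if and only if $\eps\leq1/2$. For equal diffusivities, $M_\star(1)=25\pi/3$. The range of masses in Theorem \ref{thm:blowup}(i) is non-empty for all $\eps\leq4$.
\end{remark}

\begin{remark}
Theorem \ref{thm:blowup} places no condition on the free energy, on the length-scale of $u_0$, or on the size or sign of $c_0$.
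\end{remark}

\begin{remark}
As $\eps\to\infty$ we have $M_\star(\eps)\sim\frac83\pi\eps$. There are self-similar solutions with mass of order $\eps/\log\eps$ \cite{BCD}, so this growth is optimal up to a logarithm. We do not determine the exact threshold for $\eps>1/2$.
\end{remark}

\begin{remark}
For $M\geq16\pi$ and data without symmetry, we do not exclude that the blow-up takes infinite time, at the rate \eqref{ineq:growth} or faster. At such masses two aggregates can form, and the bound in Lemma \ref{lem:balls} near one of them involves the entropy of the other.
\end{remark}

\section{Blow-up}\label{sec:blowup}
Define the free energy
\[
\F[u,c]=\int u\log u\,dx-\int uc\,dx+\frac12\int\abs{\grad c}^2dx.
\]
We begin by recalling the local theory. It is standard because
\[
\norm{\grad c(t)}_\infty\leq\norm{\grad c_0}_\infty+C\sqrt t\,\sup_{s\leq t}\norm{u(s)}_\infty,
\]
so that $u$ solves a linear Fokker-Planck equation with bounded drift for as long as it is bounded.

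\begin{proposition}[Local theory (see e.g. \cite{CC,Miz13})]\label{prop:local}
For admissible data with $M>0$, \eqref{def:PP} has a unique maximal mild solution such that, for all $T<T_{\max}$,
\[
u\in C([0,T];L^1),\qquad c\in C([0,T];H^1),\qquad u,\grad c\in L^\infty((0,T)\times\Real^2).
\]
For $t>0$ it is smooth, $u>0$, and $\int u\log(1+\abs{x}^2)dx<\infty$. The functions $c_t$, $\Delta c$ and $\grad\sqrt u$ belong to $L^2((0,T)\times\Real^2)$. The free energy is locally absolutely continuous, with
\begin{equation}\label{eq:energy}
\frac{d}{dt}\F[u,c]=-\int u\abs{\grad c-\grad\log u}^2dx-\eps\int c_t^2\,dx.
\end{equation}
If $T_{\max}<\infty$, then $\limsup_{t\to T_{\max}}\norm{u(t)}_\infty=\infty$.
\end{proposition}

We will also use the Trudinger inequality on the plane (see e.g. \cite{Ruf}):
\begin{equation}\label{ineq:Trudinger}
\int\big(e^{f^2}-1\big)dx\leq C\qquad\text{whenever }\norm{f}_2^2+\norm{\grad f}_2^2\leq1.
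\end{equation}

Introduce the self-similar variables
\[
\xi=\frac{x}{\sqrt{1+t}},\qquad\tau=\log(1+t),\qquad\theta(\tau,\xi)=(1+t)u(t,x),\qquad\psi(\tau,\xi)=c(t,x),
\]
and let $\tau_{\max}=\log(1+T_{\max})$. Define $v$ and $h$ by
\begin{equation}\label{def:vh}
v=\grad\psi-\grad\log\theta,\qquad\eps h=\Delta\psi+\theta.
\end{equation}
Thus $h=(1+t)c_t$, and \eqref{def:PP} becomes
\begin{equation}\label{sys:ss}
\theta_\tau+\grad\cdot\Big(\theta\big(v-\tfrac12\xi\big)\Big)=0,\qquad\psi_\tau=h+\tfrac12\xi\cdot\grad\psi.
\end{equation}
Since $\F[\theta,\psi]=\F[u,c]+M\tau$, the identity \eqref{eq:energy} reads
\begin{equation}\label{eq:energyss}
\frac{d}{d\tau}\F[\theta,\psi]=M-I,\qquad I:=\int\theta\abs{v}^2d\xi+\eps\int h^2d\xi.
\end{equation}
Duhamel's formula for $c$ and the bound $\norm{e^{s\Delta}u}_2\leq M(8\pi s)^{-1/2}$ give
\begin{equation}\label{ineq:psi}
\norm{\psi(\tau)}_2\leq e^{-\tau/2}\norm{c_0}_2+\frac{M}{\sqrt{2\pi\eps}}.
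\end{equation}
In this section, unless stated otherwise, constants $C$ depend only on $M$, $\eps$ and $\norm{c_0}_2$.

To prove blow-up we need $I$ to exceed $M$ on average. If all of the mass sat at the origin, $h$ would be the Gaussian $\frac{M}{4\pi}e^{-\eps\abs{\xi}^2/4}$, for which $\eps\int h^2=M^2/8\pi$. We therefore compare $h$ with such a Gaussian and use the first term of $I$ to pay for the spreading of the mass.

Write $z=\abs{\xi}^2/4$. We identify a function of $z\geq0$ with the corresponding radial function of $\xi$, and primes denote $z$-derivatives. Let
\[
\Phi(z)=\begin{cases}z&z\leq2,\\ 2+2\log(z/2)&z\geq2.\end{cases}
\]
If $\eps\leq1/2$, let $E(z)=2e^{-\eps z}$. If $\eps>1/2$, set $z_\star=2-1/\eps$ and let
\[
E(z)=\begin{cases}2-z&z\leq z_\star,\\ \eps^{-1}e^{-\eps(z-z_\star)}&z\geq z_\star.\end{cases}
\]
In both cases $E$ is $C^{1,1}$ and $E\geq(2-z)_+$. Define
\[
\Psi=\frac{\eps E-E'}{2\eps},\qquad Q=E+z\Phi'(2-\Phi')-2,
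\]
and the modified entropy
\begin{equation}\label{def:G}
\G=\F[\theta,\psi]+2\int\theta\Phi\,d\xi-\int\psi E'\,d\xi.
\end{equation}
The second term is a variant of the moment which is added to the free energy in the parabolic-elliptic theory \cite{BDP}.

\begin{proposition}[Entropy dissipation]\label{prop:G}
We have $Q\geq0$ and, for almost every $\tau$,
\begin{equation}\label{eq:Gevo}
\frac{d\G}{d\tau}=M_\star(\eps)-M-\int\theta\abs{v-\grad\Phi}^2d\xi-\eps\int(h-\Psi)^2d\xi-\int\theta Q\,d\xi.
\end{equation}
\end{proposition}

\begin{proof}
The quantity $z\Phi'(2-\Phi')$ equals $z$ for $z\leq2$, and equals $4-4/z\geq2$ for $z\geq2$. Hence $Q\geq0$.

We have $\xi\cdot\grad\Phi=2z\Phi'$ and $\abs{\grad\Phi}^2=z(\Phi')^2\leq2$. Both are bounded, so we may test the first equation of \eqref{sys:ss} with $\Phi$:
\[
\frac{d}{d\tau}\,2\int\theta\Phi\,d\xi=2\int\theta v\cdot\grad\Phi\,d\xi-2\int\theta z\Phi'\,d\xi.
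\]
Next, $\grad E=\frac12\xi E'$. By the second equation of \eqref{sys:ss} and by \eqref{def:vh},
\begin{align*}
-\frac{d}{d\tau}\int\psi E'\,d\xi&=-\int hE'\,d\xi-\int\grad E\cdot\grad\psi\,d\xi\\
&=-\int hE'\,d\xi+\int E(\eps h-\theta)\,d\xi=2\eps\int h\Psi\,d\xi-\int\theta E\,d\xi.
\end{align*}
Adding these two identities to \eqref{eq:energyss} and completing the squares gives
\[
\frac{d\G}{d\tau}=M-\int\theta\abs{v-\grad\Phi}^2d\xi-\eps\int(h-\Psi)^2d\xi+\eps\int\Psi^2d\xi-\int\theta(Q+2)\,d\xi.
\]
It remains to check that $\eps\int\Psi^2d\xi=M_\star(\eps)$. Since $d\xi=4\pi\,dz$ on radial functions,
\[
\eps\int\Psi^2d\xi=\frac\pi\eps\int_0^\infty(\eps E-E')^2dz.
\]
For $\eps\leq1/2$ this is $8\pi$. For $\eps>1/2$ it is
\[
\frac\pi\eps\left(\int_{1/\eps}^2(1+\eps s)^2ds+\frac2\eps\right)=\frac{\pi\big((1+2\eps)^3-2\big)}{3\eps^2}=8\pi+\frac{\pi(2\eps-1)^3}{3\eps^2}.\qedhere
\]
\end{proof}

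We next bound $\G$ from below in terms of $I$. Inequalities between the free energy and its dissipation were used by Winkler \cite{Winkler} to prove blow-up of radial solutions in dimensions three and higher. We have to do without symmetry. The first step is a localized virial estimate, based on the usual symmetrization of the interaction term (see e.g. \cite{SS,Wei}). As in \cite{CL}, the term $c_t$ is treated as an error controlled by the dissipation.

Fix a time $\tau>0$ at which $I<\infty$, and set
\[
\Lambda=4+I.
\]
Given a point $\xi_0$, write
\[
\rho(\xi)=\min(\abs{\xi-\xi_0},1),\qquad m(r)=\int_{B(\xi_0,r)}\theta\,d\xi.
\]
Let $\mathcal B$ be the kernel of $(1-\Delta)^{-1}$. We use two standard properties of it:
\begin{equation}\label{ineq:Bessel}
\mathcal B(\xi)\leq\frac1{2\pi}\log^+\frac1{\abs{\xi}}+C,\qquad\abs{\grad\mathcal B(\xi)+\frac{\xi}{2\pi\abs{\xi}^2}}\leq C.
\end{equation}

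\begin{lemma}[Mass in small balls]\label{lem:balls}
For all $\xi_0\in\Real^2$ and $0<r\leq1$,
\begin{equation}\label{ineq:balls}
m(r)\leq8\pi+Cr^{1/3}\Lambda^{1/2}\left(1+\int\rho\,\theta\log(1+\theta)\,d\xi\right)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{def:vh}, $\psi=\mathcal B\ast\theta+w$, where $(1-\Delta)w=\psi-\eps h$. By \eqref{ineq:psi}, $\norm{\grad w}_{H^1}^2\leq C\Lambda$. Since $\grad\theta=\theta\grad\psi-\theta v$, it follows from \eqref{ineq:Bessel} that
\begin{equation}\label{eq:static}
\grad\theta(\xi)+\frac{\theta(\xi)}{2\pi}\int\frac{\xi-\zeta}{\abs{\xi-\zeta}^2}\,\theta(\zeta)\,d\zeta=\theta(\xi)b(\xi),\qquad\abs{b}\leq\abs{v}+\abs{\grad w}+C.
\end{equation}
Apply the inequality $pq\leq p\log(1+p)+e^q-1$ with $p=\theta$ and $q=\abs{\grad w}^2/\norm{\grad w}_{H^1}^2$. Using \eqref{ineq:Trudinger} and $\rho\leq1$, we find
\begin{equation}\label{ineq:b}
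\int\rho\,\theta\abs{b}^2d\xi\leq C\Lambda\left(1+\int\rho\,\theta\log(1+\theta)\,d\xi\right).
\end{equation}

The rest of the argument is translation invariant, so we take $\xi_0=0$. For $0<R\leq1$ let
\[
\omega(\xi)=\frac{R}{R+\abs{\xi}},\qquad X(\xi)=\omega(\xi)\,\xi,\qquad J=\int\theta\omega\,d\xi\leq M.
\]
Then $\grad\cdot X=\omega+\omega^2\leq2\omega$, and $\abs{X}\leq\min(\abs{\xi},R)\leq\sqrt{R\rho}$. Moreover,
\begin{align*}
\big(X(\xi)-X(\zeta)\big)\cdot(\xi-\zeta)&=\omega(\xi)\omega(\zeta)\left(\abs{\xi-\zeta}^2+\frac{\abs{\xi}+\abs{\zeta}}{R}\big(\abs{\xi}\abs{\zeta}-\xi\cdot\zeta\big)\right)\\
&\geq\omega(\xi)\omega(\zeta)\abs{\xi-\zeta}^2.
\end{align*}
All terms in \eqref{eq:static} are integrable. We multiply by $X$, integrate by parts in the first term, and symmetrize the second. This yields
\[
-2J+\frac{J^2}{4\pi}\leq\int\theta\abs{b}\abs{X}\,d\xi\leq\sqrt{RM}\left(\int\rho\,\theta\abs{b}^2d\xi\right)^{1/2}.
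\]
If $J>8\pi$, the left side is at least $2(J-8\pi)$. Also $m(r)\leq(1+r/R)J\leq J+Mr/R$. Hence in all cases
\[
m(r)\leq8\pi+\frac{Mr}{R}+\frac{\sqrt{RM}}2\left(\int\rho\,\theta\abs{b}^2d\xi\right)^{1/2}.
\]
Take $R=r^{2/3}$ and use \eqref{ineq:b}.
\end{proof}

The right side of \eqref{ineq:balls} involves an entropy of $\theta$. The weight $\rho$ removes the contribution of an aggregate located at $\xi_0$. If there is no second aggregate, what remains is controlled by $\G$, and the two estimates close on each other. This is part (ii) of the next proposition. It is in the spirit of the improved Moser-Trudinger inequalities of \cite{ChenLi}.

\begin{proposition}[Lower bounds on the entropy]\label{prop:lower}
\mbox{}
\begin{itemize}
\item[(i)] With $S=2+\int\theta\log(1+\theta)\,d\xi$, we have $\G\geq-C\log(\Lambda S)$.
\item[(ii)] Suppose there are $\xi_0\in\Real^2$, $\kappa\in(0,1]$ and $\sigma<8\pi$ such that
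\begin{equation}\label{hyp:one}
\int_{B(\xi,\kappa\abs{\xi-\xi_0})}\theta\,d\zeta\leq\sigma\qquad\text{for all }\xi\in\Real^2.
\end{equation}
Then $\G\geq-C\log\Lambda$, where $C$ also depends on $\kappa$ and $\sigma$, but not on $\xi_0$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $\int\theta\psi\leq\frac12\int\theta\,\mathcal B\ast\theta+\frac12\norm{\psi}_2^2+\frac12\norm{\grad\psi}_2^2$. Together with \eqref{ineq:psi}, \eqref{ineq:Bessel}, $E'\in L^2$ and $\Phi\geq0$, this gives
\begin{equation}\label{ineq:Gred}
\G\geq\int\theta\log\theta\,d\xi+\int\theta\Phi\,d\xi-\frac{\W}{4\pi}-C,
\end{equation}
where
\[
\W:=\iint\log^+\frac1{\abs{\xi-\zeta}}\,\theta(\xi)\theta(\zeta)\,d\xi\,d\zeta.
\]
For $p>0$ and $q\geq0$ we have the elementary inequalities
\begin{equation}\label{ineq:Young}
pq\leq p\log^+p+e^q,\qquad p\log^-p\leq pq+e^{-q},
\end{equation}
where $\log^-p=\max(-\log p,0)$. Let $r,s>0$ and $1\leq\beta<2$. The first inequality, applied on $B(\xi,r)$ with $p=s\theta(\zeta)$ and $q=\beta\log(r/\abs{\xi-\zeta})$, gives
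\begin{equation}\label{ineq:near}
\int\theta(\zeta)\log^+\frac{r}{\abs{\xi-\zeta}}\,d\zeta\leq\frac1\beta\int_{B(\xi,r)}\theta\log^+(s\theta)\,d\zeta+\frac{2\pi r^2}{(2-\beta)s}.
\end{equation}
Note also that $e^{-\Phi}$ is integrable on $\Real^2$.

\medskip
\noindent\emph{Proof of (i).} Take $r=\Lambda^{-3/2}S^{-9/2}$. By Lemma \ref{lem:balls}, every ball of radius $r$ has mass at most $8\pi+C/S$. Apply \eqref{ineq:near} with $s=1$ and $\beta=2-1/S$, so that its last term is $2\pi r^2S\leq2\pi$. Integrating against $\theta(\xi)$ and using Fubini's theorem,
\[
\W\leq M^2\log\frac1r+\frac{8\pi+C/S}{2-1/S}\int\theta\log^+\theta\,d\xi+2\pi M.
\]
Since $\int\theta\log^+\theta\leq S$, this implies $\W\leq4\pi\int\theta\log^+\theta+C\log(\Lambda S)$. By \eqref{ineq:Young}, $\int\theta\log^-\theta\leq\int\theta\Phi+C$. Inserting both bounds in \eqref{ineq:Gred} proves (i).

\medskip
\noindent\emph{Proof of (ii).} Define the truncated entropy
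\[
H=\int\theta\log^+(\rho^2\theta)\,d\xi.
\]
We first estimate $\W$. Let $\bar\rho=\max(\rho(\xi),\rho(\zeta))$ and $r(\xi)=\kappa\rho(\xi)/2$. Since $\bar\rho\leq1$ and $\bar\rho\leq\rho(\xi)+\abs{\xi-\zeta}$,
\[
\log^+\frac1{\abs{\xi-\zeta}}\leq\log\frac1{\bar\rho}+\log^+\frac{r(\xi)}{\abs{\xi-\zeta}}+\log\Big(1+\frac2\kappa\Big).
\]
The first term contributes $\int_0^1m(r)^2\frac{dr}r$ to $\W$. For the second, fix $\beta\in[1,2)$ with $\sigma<4\pi\beta$, and apply \eqref{ineq:near} with $r=r(\xi)$ and $s=r(\xi)^2$. If $\abs{\xi-\zeta}<r(\xi)$, then $\rho(\xi)\leq2\rho(\zeta)$. Hence $s\leq\rho(\zeta)^2$ and $\xi\in B(\zeta,\kappa\abs{\zeta-\xi_0})$. By Fubini's theorem and \eqref{hyp:one},
\begin{equation}\label{ineq:W}
\W\leq\int_0^1m(r)^2\frac{dr}r+\frac\sigma\beta H+C.
\end{equation}

We turn to the entropy term. Since $\int\theta\log(1/\rho)\,d\xi=\int_0^1m(r)\frac{dr}r$,
\begin{equation}\label{eq:entsplit}
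\int\theta\log\theta\,d\xi=H+2\int_0^1m(r)\frac{dr}r-\int\theta\log^-(\rho^2\theta)\,d\xi.
\end{equation}
For $j=1,2$ let $r_j=\sup\{r\leq1:m(r)\leq4\pi j\}$, and define
\[
Y=\abs{\log(\rho/r_1)}\ \text{ where }\rho<r_2,\qquad Y=\log(1/\rho)\ \text{ where }\rho\geq r_2.
\]
Then $\int_{B(\xi_0,1)}\rho^{-2}e^{-Y}d\xi\leq6\pi$, and so $\int\rho^{-2}e^{-Y-\Phi}d\xi\leq C$. The second inequality of \eqref{ineq:Young}, with $p=\rho^2\theta$ and $q=Y+\Phi$, therefore gives
\begin{equation}\label{ineq:negent}
\int\theta\log^-(\rho^2\theta)\,d\xi\leq\int\theta Y\,d\xi+\int\theta\Phi\,d\xi+C.
\end{equation}
By Fubini's theorem,
\[
\int\theta Y\,d\xi=\int_0^{r_1}m(r)\frac{dr}r+\int_{r_1}^{r_2}\big(m(r_2)-m(r)\big)\frac{dr}r+\int_{r_2}^1\big(m(r)-m(r_2)\big)\frac{dr}r.
\]
Here $m(r_2)\leq8\pi$, with equality if $r_2<1$. On $(0,r_1)$ we have $m\leq4\pi$, and on $(r_1,r_2)$ we have $4\pi\leq m\leq8\pi$. Hence the first two integrands are at most
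\[
\frac{m(8\pi-m)}{4\pi}=2m-\frac{m^2}{4\pi}.
\]
On $(r_2,1)$ the integrand is $m-8\pi\geq0$, and $2m-m^2/4\pi\geq-\frac M{4\pi}(m-8\pi)$. Inserting \eqref{ineq:W}, \eqref{eq:entsplit} and \eqref{ineq:negent} in \eqref{ineq:Gred}, we obtain
\begin{equation}\label{ineq:GH}
\G\geq\Big(1-\frac\sigma{4\pi\beta}\Big)H-\Big(1+\frac M{4\pi}\Big)\int_0^1\big(m(r)-8\pi\big)_+\frac{dr}r-C.
\end{equation}

We now feed $H$ back into Lemma \ref{lem:balls}. We have
\[
\rho\log(1+\theta)\leq2\rho\log\frac1\rho+\log2+\log^+(\rho^2\theta)\leq2+\log^+(\rho^2\theta).
\]
Thus \eqref{ineq:balls} gives $(m(r)-8\pi)_+\leq\min\big(M,\,Cr^{1/3}\Lambda^{1/2}(1+H)^{1/2}\big)$, and consequently
\[
\int_0^1\big(m(r)-8\pi\big)_+\frac{dr}r\leq C\log\Lambda+C\log(1+H).
\]
The coefficient of $H$ in \eqref{ineq:GH} is positive, so that term absorbs $C\log(1+H)$ up to a constant. This proves (ii).
\end{proof}

\begin{proof}[\textbf{(Proof of Theorem \ref{thm:blowup})}]
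Let $\delta=M-M_\star(\eps)>0$ and $y=-\G$. Recall that $\abs{\grad\Phi}^2\leq2$ and $\eps\int\Psi^2=M_\star$. By \eqref{eq:Gevo}, for almost every $\tau$,
\begin{equation}\label{ineq:y}
\frac{dy}{d\tau}\geq\max\Big(\delta,\ \frac12I-2M-M_\star\Big)\geq\nu\Lambda,
\end{equation}
where $\nu>0$ depends only on $M$ and $\eps$.

We claim that in cases (i) and (ii), the hypothesis \eqref{hyp:one} holds at every time, with $\kappa$ and $\sigma$ independent of time.

In case (i), let $B(\xi_0,\lambda)$ be a ball of least radius among those with mass at least $M/2$. It exists because $\theta\in L^1\cap L^\infty$. If $\abs{\xi-\xi_0}/2<\lambda$, then $B(\xi,\abs{\xi-\xi_0}/2)$ has mass less than $M/2$, by minimality. Otherwise this ball is disjoint from $B(\xi_0,\lambda)$, and again its mass is at most $M/2$. So \eqref{hyp:one} holds with $\kappa=1/2$ and $\sigma=M/2<8\pi$.

In case (ii) we have $k\geq2$, and the symmetry is preserved by uniqueness. Take $\xi_0=0$ and $\kappa=\sin(\pi/k)$. The $k$ rotated copies of $B(\xi,\kappa\abs{\xi})$ are disjoint and have equal mass. So \eqref{hyp:one} holds with $\sigma=M/k<8\pi$.

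In both cases Proposition \ref{prop:lower}(ii) provides a constant $C_1$ such that $\Lambda\geq e^{y/C_1}$ for almost every $\tau$. By \eqref{ineq:y},
\[
\frac{d}{d\tau}e^{-y/C_1}\leq-\frac\nu{C_1}.
\]
Therefore $\tau_{\max}\leq C_1\nu^{-1}e^{\G(0)/C_1}<\infty$. This proves (i) and (ii).

To prove (iii), suppose that $\tau_{\max}=\infty$. By Proposition \ref{prop:lower}(i), there is $C_2$ such that $\Lambda S\geq e^{2y/C_2}$ for almost every $\tau$. Let $Z_0$ be the set of $\tau$ at which $\Lambda\geq e^{y/C_2}$. By \eqref{ineq:y},
\[
\nu\abs{Z_0}\leq\int_0^\infty\frac{dy}{d\tau}\,e^{-y/C_2}\,d\tau\leq C_2e^{\G(0)/C_2}<\infty.
\]
For almost every $\tau\notin Z_0$ we have $S\geq e^{y/C_2}$, and $y\geq\delta\tau-\G(0)$. Hence, at the corresponding times $t$,
\[
2+M\log\big(1+(1+t)\norm{u(t)}_\infty\big)\geq S\geq e^{-\G(0)/C_2}(1+t)^{\delta/C_2}.
\]
For any $0<\gamma<\delta/C_2$, this gives \eqref{ineq:growth} at all such times which are large enough. Since $d\tau=dt/(1+t)$, the remaining times $t\geq1$ form a set $Z$ with $\int_Zdt/t<\infty$.
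\end{proof}

\section{Spreading solutions}\label{sec:spread}
We now look for radial steady states of \eqref{sys:ss}, using the reduction to an ODE from \cite{NSY,BCD}. Again write $z=\abs{\xi}^2/4$. For $a>0$ consider
\begin{equation}\label{sys:ODE}
h'+\eps h=U,\qquad U'=-\Big(1+\frac hz\Big)U,\qquad h(0)=0,\quad U(0)=a.
\end{equation}
This is equivalent to the Volterra system
\begin{equation}\label{sys:Volterra}
h(z)=\int_0^ze^{-\eps(z-s)}U(s)\,ds,\qquad U(z)=a\exp\Big(-z-\int_0^z\frac{h(s)}s\,ds\Big).
\end{equation}
It has a unique solution, which depends continuously on $a$. The solution is global because $0<U\leq ae^{-z}$, and $h$ also decays exponentially.

Set $\theta=U$ and $\psi=\int_z^\infty h(s)\frac{ds}s$. Then $v=\xi/2$, $\Delta\psi=(z\psi')'=\eps h-\theta$, and $\frac12\xi\cdot\grad\psi=-h$. So $(\theta,\psi)$ is an admissible steady state of \eqref{sys:ss}. Its mass is $4\pi\mu$, where
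\[
\mu=\mu(a)=\int_0^\infty U\,dz.
\]

To decide whether $\mu>2$, we use the completion of the square from Proposition \ref{prop:G}, with the Gaussian as reference profile. When $\eps>1/2$ the analogue of $Q$ is then negative near the origin, and for large $a$ this term dominates the others by a logarithm.

\begin{proof}[\textbf{(Proof of Theorem \ref{thm:spread})}]
The function $\mu(a)$ is continuous and $\mu(a)\leq a$. It therefore suffices to find one value of $a$ with $\mu(a)>2$. Suppose instead that $\mu(a)\leq2$ for all $a$. We let $a\to\infty$ and set $\eta=2/a\leq1$. In this proof, constants depend only on $\eps$.

By \eqref{sys:Volterra},
\begin{equation}\label{ineq:h}
0\leq h(z)\leq\int_0^zU\,ds\leq\min(2,az)\leq\frac{4z}{z+\eta}.
\end{equation}
By \eqref{sys:ODE}, $(zU)'=(1-h)(h'+\eps h)-zU$. Integrating,
\begin{equation}\label{eq:Pohozaev}
zU=h-\frac{h^2}2+\int_0^z\big(\eps h-\eps h^2-sU\big)\,ds.
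\end{equation}

We first obtain two-sided bounds on $U$. The function $V=U^{-1/2}$ satisfies $V'=\frac12(1+h/z)V$. Differentiating once more and using \eqref{eq:Pohozaev},
\begin{align*}
\frac{2z^2V''}{V}&=\frac{(z+h)^2}2+zh'-h\\
&=\frac{z^2}2+(1-\eps)zh+\int_0^z\big(\eps h-\eps h^2-sU\big)\,ds.
\end{align*}
By \eqref{ineq:h}, for $0<z\leq1$ the right side is at most $Cz^2/(z+\eta)$ in absolute value. Thus
\[
\abs{V''}\leq\frac{CV}{z+\eta},\qquad V(0)=\frac{\sqrt a}2\,\eta,\qquad\frac{\sqrt a}2\leq V'(0)\leq\frac{3\sqrt a}4.
\]
As long as $z\leq1$ and $V\leq\sqrt a(z+\eta)$, we have $\abs{V'(z)-V'(0)}\leq C\sqrt a\,z$. By a continuity argument there is $z_0\in(0,1]$, independent of $a$, such that $\sqrt a/4\leq V'\leq\sqrt a$ on $[0,z_0]$. Since also $e^zU$ is decreasing,
\[
\frac{\eta}{2(z+\eta)^2}\leq U\leq\frac{8\eta}{(z+\eta)^2}\quad\text{for }z\leq z_0,\qquad U\leq C\eta e^{-z}\quad\text{for }z\geq z_0.
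\]
For small $\eta$ it follows that $\mu\geq1/4$ and
\begin{equation}\label{ineq:moments}
\begin{gathered}
\frac1C\,\eta\log\frac1\eta\leq\int_0^\infty zU\,dz\leq C\eta\log\frac1\eta,\\
\int_0^\infty z^2U\,dz\leq C\eta,\qquad\int_z^\infty U\,ds\leq\frac{C\eta}{z+\eta}.
\end{gathered}
\end{equation}

Next we compare $h$ with the Gaussian. By \eqref{sys:Volterra},
\[
h(z)-\mu e^{-\eps z}=-e^{-\eps z}\int_z^\infty U\,ds+\int_0^ze^{-\eps(z-s)}\big(1-e^{-\eps s}\big)U(s)\,ds.
\]
By \eqref{ineq:moments}, the first term has norm $O(\sqrt\eta)$ in $L^2(0,\infty)$. By Young's convolution inequality, the second has norm at most $C\int sU\,ds=O(\eta\log(1/\eta))$. Hence
\begin{equation}\label{ineq:hGauss}
\int_0^\infty\big(h-\mu e^{-\eps z}\big)^2dz\leq C\eta.
\end{equation}

Integrating the first equation of \eqref{sys:ODE} against $1$ and against $e^{-\eps z}$ gives
\[
\eps\int_0^\infty h\,dz=\mu,\qquad2\eps\int_0^\infty he^{-\eps z}dz=\int_0^\infty Ue^{-\eps z}dz.
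\]
Letting $z\to\infty$ in \eqref{eq:Pohozaev} then gives $\mu=\eps\int h^2dz+\int zU\,dz$. Completing the square, we arrive at
\[
\mu-\frac{\mu^2}2=\eps\int_0^\infty\big(h-\mu e^{-\eps z}\big)^2dz+\int_0^\infty U\Big(z-\mu\big(1-e^{-\eps z}\big)\Big)dz.
\]
Since $\abs{1-e^{-\eps z}-\eps z}\leq\eps^2z^2/2$, the bounds \eqref{ineq:moments} and \eqref{ineq:hGauss} imply
\begin{equation}\label{eq:final}
\mu\Big(1-\frac\mu2\Big)=(1-\eps\mu)\int_0^\infty zU\,dz+O(\eta).
\end{equation}
The right side tends to zero and $\mu\geq1/4$, so $\mu\to2$ as $a\to\infty$. Then $1-\eps\mu\to1-2\eps<0$. By the lower bound in \eqref{ineq:moments}, the right side of \eqref{eq:final} is negative for large $a$. The left side is non-negative because $\mu\leq2$. This contradiction proves the theorem.
\end{proof}

\end{document}
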